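\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sad}{\mathfrak s}
\newcommand{\NW}{\mathrm{NW}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\SE}{\mathrm{SE}}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\CKh}{CKh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\per}{per}

\title{On the hardness of Khovanov homology for a fixed number of strands}
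\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Przytycki and Silvero conjectured that the Khovanov homology of a closed braid on a fixed number of strands can be computed in polynomial time, and Kelom\"aki and Sch\"utz proved this for $3$ strands. We show that the problem is $\#$P-hard for every fixed number $t\geq 6$ of strands, with coefficients in $\Z$ or $\F_2$. The conjecture is therefore false unless $\mathrm P=\mathrm{NP}$. The problem stays hard if the closure is a knot and only the lowest $n^\varepsilon$ homological degrees are required, where $n$ is the number of crossings. We also prove hardness for arborescent knots with diagrams of bounded width.
\end{abstract}

\section{Introduction}

Khovanov homology \cite{Kh} determines the Jones polynomial, which is $\#$P-hard to compute for general link diagrams \cite{JVW}. This source of hardness disappears when the diagrams are narrow. The Jones polynomial can be computed in polynomial time for closed braids on a fixed number of strands \cite{MS}, and more generally for diagrams of bounded treewidth \cite{Mak}. Bar-Natan's scanning algorithm \cite{BN2} exploits narrow diagrams very effectively in practice, and it is natural to expect that Khovanov homology behaves like the Jones polynomial.

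\begin{conjecture}[Przytycki, Silvero \cite{PS}]\label{conj}
For each fixed $t$, the Khovanov homology of the closure of a braid on $t$ strands can be computed in time polynomial in the number of crossings.
\end{conjecture}

Przytycki and Silvero verified this for the extreme quantum degree of $4$-braids. Kelom\"aki and Sch\"utz \cite[Theorem 1.3]{KS} proved the conjecture for $t=3$. The Betti numbers are already exponentially large in that case, so it is understood that multiplicities in the output are written in binary. They also pointed out that no promising candidate for a hardness reduction was known. We give a reduction from the permanent. Hardness is always meant with respect to polynomial time Turing reductions.

\begin{theorem}\label{thm:main}
Fix $t\geq 6$. Given a braid word $b$ on $t$ strands whose closure $L_b$ is a knot, it is $\#$P-hard to compute the numbers $\dim \Kh^{i,*}(L_b;\F_2)$, $i\in\Z$. It is also $\#$P-hard to compute $\Kh(L_b;\Z)$. Hence Conjecture \ref{conj} is false unless every function in $\#\mathrm P$ is computable in polynomial time; in particular it is false if $\mathrm P\neq\mathrm{NP}$.
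\end{theorem}

The same holds for odd Khovanov homology, which has the same reduction modulo $2$ \cite{ORS}.

Write $n(L)$ and $n_-(L)$ for the numbers of crossings and of negative crossings of a diagram. For all fixed $k$ and $t$, the groups in homological degrees $i\leq -n_-(L_b)+k$ can be computed in polynomial time \cite[Theorem 1.4]{KS}. Here $k$ cannot be allowed to grow like any power of the length of $b$.

\begin{theorem}\label{thm:extremal}
Fix $t\geq6$ and $\varepsilon>0$. Both problems in Theorem \ref{thm:main} remain $\#$P-hard if only the homological degrees $i\leq -n_-(L_b)+n(L_b)^{\varepsilon}$ are required.
\end{theorem}

Our braids are obtained from knots of a very simple kind. The \emph{width} of a diagram is the largest number of points in which it meets a horizontal line.

\begin{theorem}\label{thm:arb}
It is $\#$P-hard to compute Khovanov homology over $\F_2$ for arborescent knots presented as closures of tangle diagrams of width at most $6$ with two ends at the top and two at the bottom.
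\end{theorem}

The Jones polynomials of all these knots can be computed in polynomial time, so the hardness is invisible in the Euler characteristic. It comes from direct sum decompositions. We define a class of \emph{negligible} complexes of four-ended tangles, which is an ideal under stacking. Let $R_M$ be the complex of the rational tangle of slope $2/(4M+1)$. We show that, modulo negligible complexes, $R_1,R_2,\dots$ multiply like independent commuting variables. We then realize a sum of two variables by a single tangle.

\begin{proposition}\label{prop:gadget}
For $1\leq M<M'$ there is an arborescent tangle $\Gamma_{M,M'}$ whose complex satisfies
\[
\Gamma_{M,M'}\simeq R_M\oplus R_{M'}^{\oplus\,(8(M'-M)-4)}\oplus(\text{negligible}).
\]
It has no closed components, joins its ends in the same way as the trivial $2$-braid, and has an explicit diagram of width at most $6$ with $O(M')$ crossings.
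\end{proposition}

Stacking these tangles multiplies linear forms, and one coefficient of the product is a permanent. To pass to braids we replace caps and cups by long twists. This is possible because the closure is a knot, and it is the reason for excluding closed components.

We use the algebraic description of four-ended tangles by Kotelskiy, Watson and Zibrowius \cite{KWZ}. Their division of multicurves into rational and special components \cite{KWZ2} is the model for our decompositions, although we do not use that classification. The closest earlier computations are Thompson's for rational tangles \cite{Tho} and Manion's for three-strand pretzel links \cite{Man}. The effect of long twists is due to Rozansky \cite{Roz} and Willis \cite{Wil}. Discarding negligible summands of tensor products follows Benson and Carlson \cite{BC}. The linear algebra of Section \ref{sec:products} was suggested by the description of vector bundles on the cuspidal cubic \cite{BD}, whose connection with the algebra below appears in \cite{LP}.

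\textbf{What is left of Conjecture \ref{conj}?} It holds for $t\leq3$ and, if $\mathrm P\neq\mathrm{NP}$, fails for $t\geq6$. We do not settle $t=4$ or $t=5$. Our argument uses characteristic $2$ and says nothing about rational coefficients.

\section{Preliminaries}

Throughout, $\F=\F_2$. We work in Bar-Natan's category of undotted cobordisms over $\F$, modulo the sphere, torus and four-tube relations \cite{BN1}, and we also set every cobordism with a handle equal to zero. This is the category $\mathrm{Cob}_{/l}$ of \cite{KWZ} with $H=0$. Planar composition and isotopy invariance pass to this quotient. We use the same symbol for a tangle and its complex.

For two points $a,b$ of a crossingless diagram, let $x_{ab}$ be the identity cobordism with a tube joining the sheets through $a$ and $b$. In dotted notation it is a dot at $a$ plus a dot at $b$. It vanishes if $a$ and $b$ lie on one curve, it satisfies $x_{ab}+x_{bc}=x_{ac}$, and it commutes with every cobordism that is a product near $a$ and $b$.

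Consider tangles with the four ends $\NW,\NE,\SW,\SE$. Let $I$ consist of two vertical arcs and let $E$ be the other crossingless matching. By delooping and \cite[Theorem 1.1]{KWZ}, every object is a sum of shifted copies of $I$ and $E$. The morphisms between these have the basis
\[
\id_I,\quad \id_E,\quad \sad\colon I\to E,\quad \sad'\colon E\to I,\quad x=\sad'\sad,\quad \xi=\sad\sad',
\qquad\text{with}\qquad \sad\sad'\sad=\sad'\sad\sad'=0,
\]
where $\sad,\sad'$ are the saddles. More generally we write $x=x_{\SW,\SE}=x_{\NW,\NE}$ on any diagram. This commutes with all morphisms and vanishes on $E$.

Let $Y\otimes Z$ denote $Z$ stacked on top of $Y$. On it, $x=x\otimes1=1\otimes x$. Reflecting crossingless diagrams in a horizontal line reverses $\otimes$ and fixes $I,E,\sad,\sad'$, so $Y\otimes Z\cong Z\otimes Y$ for all complexes. This is the argument for mutation invariance in \cite{KWZ}.

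A generator $a$ in homological degree $h$ with quantum shift $j$ has $\delta(a)=h-j/2$. A component $f\colon a\to b$ consisting of $k$ saddles has \emph{degree} $\delta(b)-\delta(a)+k/2$, so differentials have degree $1$. We write $\Mor(Y,Z)$ for the complex of morphisms of all bidegrees, $\Hom(Y,Z)$ for its homology, and $\Hom^i(Y,Z)$ for the part of degree $i$. Bases are always chosen bihomogeneous. Grading shifts of summands are suppressed in homotopy equivalences.

Let $Q_c$ be the rational tangle of slope $c=p/q$. We normalize so that $Q_0=I$, $Q_\infty=E$, and $Q_1$ is the crossing $\sigma=[I\to E]$. Adding a copy of $\sigma$ on top sends $(p,q)$ to $(p+q,q)$. Adding one on the right is an operation $\rho$ which sends $(p,q)$ to $(p,q+p)$. A \emph{twisting} is a composite of these two operations and their inverses. Twistings are degree preserving autoequivalences of the homotopy category, and they realize all of $\mathrm{PSL}_2(\Z)$ on slopes. The way $Q_{p/q}$ joins its ends depends only on $(p,q)$ modulo $2$: as $I$, $\sigma$ or $E$ does for $(0,1)$, $(1,1)$ or $(1,0)$ respectively. Let $T^*$ be the reflection of a tangle $T$ in a horizontal plane, so that $Q_c^*=Q_{-c}$. We need four standard facts.

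\begin{enumerate}
\item[(F1)] \emph{Gluing.} For a tangle $T$, the complex $\Mor(I,T)$ is the reduced Khovanov complex of the closure of $T$, which joins $\NW$ to $\SW$ and $\NE$ to $\SE$ \cite[\S4]{KWZ}. Also $\Mor(Y,Z\otimes T)\cong\Mor(Y\otimes T^*,Z)$, compatibly with $x$. Indeed, the morphisms between two crossingless diagrams depend only on the closed curves obtained by gluing them.

\item[(F2)] \emph{Duality.} For an endomorphism of a delooped complex, let $\Tr$ be the sum of the coefficients of $x$ and $\xi$ on the diagonal. Then $\Tr(fg)=\Tr(gf)$, and this is a perfect pairing between $\Hom^i(Y,Z)$ and $\Hom^{1-i}(Z,Y)$. It is already perfect on the basis above.

\item[(F3)] \emph{Rational tangles.} If $p/q\neq p'/q'$, then $\Hom(Q_{p/q},Q_{p'/q'})$ has dimension $|pq'-p'q|$ and lies in a single degree, since two-bridge links are thin \cite{MO}. The space $\Hom(Q_c,Q_c)\cong\Hom(I,I)$ has a basis $\id,\omega$ in degrees $0,1$. Here $\omega=x_{ab}$ for any two ends $a,b$ on different strands.

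\item[(F4)] \emph{Twists.} The complex $Y\otimes E$ is equivalent to a sum of copies of $E$, because a complex with two ends is a complex of vector spaces times an arc. By (F1), the components of $1\otimes\sad\colon Y\to Y\otimes E$ form a basis of $\Hom(Y,E)$, and its cone is $Y\otimes\sigma$. By conjugation, for each slope $c=p_0/q_0$ there is a twisting $\tau_c$ such that $\tau_cY$ is the cone of the map $Y\to\bigoplus Q_c$ given by a basis of $\Hom(Y,Q_c)$. It acts on slopes by
\[
(p,q)\mapsto(p,q)+(p_0q-q_0p)\,(p_0,q_0).
\]
These are the twist functors of Khovanov and Seidel \cite{KhS}.
\end{enumerate}

\subsection{Sliding points and negligible complexes}

Let $u$ be a variable of homological degree $1$ and quantum degree $2$, so that $\delta(u)=0$. We deform differentials $d$ to $d+ux_{ab}$. The next lemma is a form of the familiar argument for moving dots, compare \cite{HN,BS,Wil}.

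\begin{lemma}\label{lem:slide}
Let $b,b'$ lie on the same strand of a diagram. Then the complexes with differentials $d+ux_{ab}$ and $d+ux_{ab'}$ are isomorphic over $\F[u]$. This remains true if further terms $u_jx_{a_jb_j}$ are added to both differentials, or if part of the diagram away from the arc $bb'$ is replaced by an arbitrary complex.
\end{lemma}

\begin{proof}
It suffices to pass one crossing. Let $\eta$ be the reverse of the saddle at that crossing. Then $\eta^2=0$ and $d\eta+\eta d=x_{bb'}$, and $\eta$ commutes with all tube maps. Also $x_{bb'}\eta=0$, since this cobordism has a handle. Hence $1+u\eta$ is the required isomorphism.
\end{proof}

Let $a,b$ be two ends. Call a complex $Y$ \emph{$ab$-trivial} if $(Y[u],d+ux_{ab})\cong(Y[u],d)$ over $\F[u]$. Looking at the coefficient of $u$ shows that $x_{ab}$ is then null-homotopic. Call $Y$ \emph{negligible} if it is a direct summand, up to homotopy, of a complex that is trivial for the ends $\SW,\SE$. Put
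\[
\nu(Y,Z)=\dim_\F\bigl(\text{$\F[u]$-torsion of }H(\Mor(Y,Z)[u],\,d+ux)\bigr).
\]
Since $x$ commutes with all morphisms, $\nu$ is homotopy invariant and additive in each variable.

\begin{lemma}\label{lem:negl}
\begin{enumerate}
\item If $Y$ is negligible, then so is $Y\otimes Z$, and $\nu(Y,Z)=\nu(Z,Y)=0$ for all $Z$.
\item If $q$ is even, then $Q_{p/q}$ is negligible.
\item If $\Hom(Q_c,Y)=0$ and $a,b$ are the ends of one strand of $Q_c$, then $Y$ is equivalent to an $ab$-trivial complex.
\item If $c,c'$ have odd denominators, then $\nu(Q_c,Q_{c'})$ is $1$ for $c=c'$ and $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim 1 follows from the definitions and $x=x\otimes 1$. Claim 2 follows from Lemma \ref{lem:slide}, because $\SW$ and $\SE$ lie on one strand.

For Claim 3, first let $c=\infty$. By (F2) and (F4), $Y\otimes E$ has a contraction $\kappa$. The map $\eta=(1\otimes\sad')\kappa(1\otimes\sad)$ satisfies $d\eta+\eta d=x$ and $x\eta=0$. It is nilpotent, as it lowers the homological degree. So $1+u\eta$ is an isomorphism from $(Y[u],d)$ to $(Y[u],d+ux)$. In general write $Q_c=\beta E$ and $Y\simeq\beta Y'$ for a twisting $\beta$. Apply the first case to $Y'$, and slide the two points outwards through the crossings of $\beta$.

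For Claim 4, transfer the deformed differential to $\Hom(Q_c,Q_{c'})[u]$ by Gaussian elimination. It has degree $1$, so by (F3) it vanishes for $c\neq c'$. For $c=c'$ it is $\id\mapsto u\omega$, and the homology is $\F[u]/(u)$.
\end{proof}

\section{Products of rational tangles}\label{sec:products}

Let $V,W$ be finite dimensional graded vector spaces. Let $N\colon V\to V$ be a linear map and $\varphi\colon V\to W$ a surjection, both raising the homological degree by one. The associated \emph{standard complex} is
\[
(V\otimes I)\oplus(W\otimes E),\qquad d=xN+\sad\varphi,
\]
with the copies of $I$ in $\delta=0$ and those of $E$ in $\delta=1/2$. Put $K=\ker\varphi$. The main example is the horizontal twist \cite[\S6.2]{Kh}
\[
P_m=Q_{1/m}\simeq\bigl[\,I\xrightarrow{\,x\,}I\xrightarrow{\,x\,}\cdots\xrightarrow{\,x\,}I\xrightarrow{\,\sad\,}E\,\bigr].
\]
Here $V=\F[z]/(z^m)$, the map $N$ is multiplication by $z$, and $\varphi$ is the coefficient of $z^{m-1}$. Let $\pi\colon P_m\to I$ be the projection to the generator $1$. Let $\iota\colon I\to P_m$ be $x$ times the inclusion of that generator. These are chain maps of degrees $0$ and $1$. The complex $P_{m+1}$ is the cone of $\iota$, and $\iota\pi=\omega$ because $\Tr(\iota\pi)=1$.

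\begin{lemma}\label{lem:standard}
\begin{enumerate}
\item The cone of a degree $1$ map between standard complexes is isomorphic to a standard complex.
\item For $0\leq p/q\leq1$, the tangle $Q_{p/q}$ has a standard complex with $\dim V=q$ and $\dim W=p$.
\item With these gradings, $\Hom(Q_c,Q_{c'})$ lies in degree $0$ for $1\geq c>c'\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone has differential $xN+\sad\varphi+\xi N'$ with $\varphi$ surjective. Choose $\psi\colon W\to V$ with $\varphi\psi=N'$. Conjugation by $1+\sad'\psi$ removes the last term, which proves Claim 1.

Morphisms between standard complexes $Y,Y'$ have degree $0$ or $1$. Counting them gives
\[
\dim\Hom^0(Y,Y')-\dim\Hom^1(Y,Y')=\dim W\dim V'-\dim V\dim W'.
\]
With (F3), this shows that Claim 3 holds for any two slopes satisfying Claim 2. Claim 2 holds for $0$ and $1$. If it holds for Farey neighbours $c>c'$, then $\Hom(Q_{c'},Q_c)$ is spanned by one map of degree $1$. By (F4) its cone is the rational tangle whose slope is the mediant. Claim 2 follows by induction.
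\end{proof}

For a product $Y$ of two standard complexes put
\[
V=V_1\otimes V_2,\quad N=N_1+N_2,\quad \varphi=(\varphi_1\otimes1,\,1\otimes\varphi_2),\quad K=K_1\otimes K_2,\quad K^+=\ker(\varphi_1\otimes\varphi_2).
\]
The copies of $I$ in $Y$ are indexed by $V$, and $dv=xNv+\sad\varphi v$. Since $x\otimes\id_E=0$, the differential of $\varphi v$ lies in the copies of $E\otimes E$, and it vanishes for $v\in K^+$. After delooping, all copies of $E$ have $\delta\geq1/2$. If $Y$ is itself standard, we put $K^+=V$.

For even $n\geq2$ let $J=\{0,1,\dots,n-2,n\}$ and
\[
U(Y)=\{y\in V\mid N^iy\in K\text{ for all }i\in J,\ N^{n-1}y\in K^+\}.
\]

\begin{lemma}\label{lem:maps}
Let each of $Y,Y'$ be standard or a product of two standard complexes. A chain map $f\colon Y\to Y'$ of degree $0$ acts on the copies of $I$ by a linear map $f_0\colon V\to V'$, and
\[
\text{\rm(a) } f_0K\subset K',\qquad \text{\rm(b) } f_0N=N'f_0\text{ on }K,\qquad \text{\rm(c) }(f_0N+N'f_0)K^+\subset K'.
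\]
For each $y\in U(Y)$ there is a chain map $f_y\colon P_n\to Y$ of degree $0$ sending $1$ to $y$. If $Y$ is standard, then $y\mapsto f_y$ is an isomorphism $U(Y)\cong\Hom^0(P_n,Y)$.
\end{lemma}

\begin{proof}
In degree $0$ the only components out of a copy of $I$ are identities. The only components out of a copy of $E$ with $\delta=1/2$ are identities and $\sad'$. So the equation $fdv=dfv$ says
\[
f(\varphi v)=(\varphi'f_0v)\,\id_E+(f_0Nv+N'f_0v)\,\sad'.
\]
For $v\in K$ this gives (a) and (b). For $v\in K^+$ the differential of the right side is zero. The first term contributes only to copies of $E\otimes E$. The second contributes $\xi\varphi'(f_0Nv+N'f_0v)$ in the other summands. This gives (c).

Define $f_y$ by $z^i\mapsto N^iy$ for $0\leq i<n$, and on $E$ by $(\varphi N^{n-1}y)\id_E+(N^ny)\sad'$. The conditions defining $U(Y)$ make this a chain map. If $Y$ is standard, then (a)--(c) and the displayed formula show that every chain map of degree $0$ has this form. There are no morphisms of degree $-1$, hence no homotopies.
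\end{proof}

Let $X$ be standard with data $V,W,N,\varphi,K$, and let $n$ be even. In $P_n\otimes X$ put $y_i(v)=(z+N)^i(1\otimes v)$, and write $K_P=\langle1,\dots,z^{n-2}\rangle$. If $i\in J$ and $\varphi N^jv=0$ for all $j\in J$ with $j<i$, then
\begin{equation}\label{eq:binom}
y_i(v)\equiv1\otimes N^iv\pmod{K_P\otimes K}.
\end{equation}
This follows from the binomial theorem. For $i=n$ we use that $z^n=0$ and that the terms $z\otimes N^{n-1}v$ and $z^{n-1}\otimes Nv$ have the even coefficient $n$. Moreover $y_{n-1}(v)\in K^+$ whenever $v\in K$, since its coefficient of $z^{n-1}$ is $v$.

\begin{lemma}\label{lem:lift}
Let $X$ be standard and $n\geq2$ even. For $v\in U(X)$ there is a map $h_v\colon P_n\to P_n\otimes X$ of degree $0$ which sends $1$ to $1\otimes v$ and satisfies $(\pi\otimes1)h_v=f_v$. If $v\neq0$, then $(\iota\otimes1)f_v\neq0$ in $\Hom^1(P_n,P_n\otimes X)$.
\end{lemma}

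\begin{proof}
By \eqref{eq:binom} we have $1\otimes v\in U(P_n\otimes X)$, so we can take $h_v=f_{1\otimes v}$.

Suppose $(\iota\otimes1)f_v=0$. Then $f_v$ lifts to the cone $P_{n+1}\otimes X$ of $\iota\otimes1$. The lift sends $1$ to some $y=\sum_{j=0}^nz^j\otimes v_j$ with $v_0=v$. By Lemma \ref{lem:maps}(a)--(c), the coefficient of $z^n$ in $(z+N)^iy$ vanishes for $i\in J$. That is,
\[
\sum_{k=0}^{i}\binom ikN^{i-k}v_{n-k}=0\qquad(i\in J).
\]
The equations for $i=0,\dots,n-2$ give $v_n=\dots=v_2=0$. The equation for $i=n$ then reads $v_0+nNv_1=0$, so $v=0$.
\end{proof}

\begin{proposition}\label{prop:split}
Let $n\geq2$ be even, let $0\leq p/q<1/n$, and put $\mu=q-np$. There is a negligible complex $S$ with
\[
P_n\otimes Q_{p/q}\simeq P_n^{\oplus\mu}\oplus S,\qquad P_{n+1}\otimes Q_{p/q}\simeq Q_{(p+\mu)/(q+n\mu)}\oplus S.
\]
\end{proposition}

\begin{proof}
Let $X$ be a standard complex of $Q_{p/q}$. By (F3) and Lemmas \ref{lem:standard} and \ref{lem:maps}, the space $U=U(X)$ has dimension $\mu$ and is isomorphic to all of $\Hom(P_n,X)$. Choose a basis $v_1,\dots,v_\mu$ of $U$. Let $c_1,\dots,c_\mu\in\Hom^1(X,P_n)$ be dual to the $f_{v_a}$ under (F2). We claim that
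\begin{equation}\label{eq:factor}
\iota\otimes1=\sum_a h_{v_a}c_a\qquad\text{in }\Hom^1(X,P_n\otimes X).
\end{equation}

By (F2) it suffices to pair both sides with an arbitrary $g\in\Hom^0(P_n\otimes X,X)$. Put $\gamma(v)=g_0(1\otimes v)$. Since $\iota\otimes 1$ vanishes on the copies of $E$, the left side gives the trace of $\gamma$ on $V$. Since $gh_v=f_{\gamma v}$ for $v\in U$, the map $\gamma$ preserves $U$, and the right side gives its trace on $U$. So we must show that $\gamma$ has trace zero on $V/U$.

By (a), $\gamma$ induces a map $\bar\gamma$ on $W=V/K$. Let $i\in J$, and suppose $\varphi N^jv=0$ for all $j\in J$ with $j<i$. By \eqref{eq:binom}, $y_j(v)\in K_P\otimes K$ for these $j$. Applying (b) repeatedly, and (c) in the last step if $i=n$, we get $N^i\gamma v\equiv g_0y_i(v)$ modulo $K$. Now \eqref{eq:binom} and (a) give
\begin{equation}\label{eq:triangular}
\varphi N^i\gamma v=\bar\gamma\,\varphi N^iv.
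\end{equation}
The map $(\varphi N^i)_{i\in J}\colon V/U\to W^{\oplus n}$ is injective, and both sides have dimension $np$, so it is an isomorphism. By \eqref{eq:triangular}, $\gamma$ is block triangular in these coordinates, with $n$ diagonal blocks equal to $\bar\gamma$. Its trace is $n\tr\bar\gamma=0$. This proves \eqref{eq:factor}.

By Lemma \ref{lem:lift}, the map $f\mapsto(\iota\otimes1)f$ is injective on $\Hom^0(P_n,X)$. Its transpose under (F2) is surjective, so $c_a=r_a(\iota\otimes1)$ for some $r_a\in\Hom^0(P_n\otimes X,P_n)$. Each $r_ah_{v_b}$ is a scalar by (F3). Substituting \eqref{eq:factor} shows that these scalars form the identity matrix.

Thus $P_n\otimes X\simeq P_n^{\oplus\mu}\oplus S$, where the first summand is included by the maps $h_{v_a}$. By \eqref{eq:factor}, the map $\iota\otimes1$ has components $(c_1,\dots,c_\mu,0)$. Its cone $P_{n+1}\otimes X$ is therefore $\tau_{1/n}X\oplus S$, and (F4) gives the slope. Finally $S$ is negligible by Lemma \ref{lem:negl}, being a summand of $P_n\otimes X$.
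\end{proof}

For a finitely supported sequence $a=(a_M)_{M\geq1}$ of nonnegative integers, put $R^a=\bigotimes_MR_M^{\otimes a_M}$, where $R_M=Q_{2/(4M+1)}$.

\begin{corollary}\label{cor:indep}
We have $\nu(R^a,R^b)=1$ if $a=b$, and $\nu(R^a,R^b)=0$ otherwise.
\end{corollary}

\begin{proof}
Proposition \ref{prop:split} with $n=2M$ gives $P_{2M+1}\otimes P_{2M+1}\simeq R_M\oplus(\text{negligible})$. So it suffices to prove the statement for the products $P^a=\bigotimes_MP_{2M+1}^{\otimes a_M}$.

For a slope $c=p/q$ in $[0,1/n)$ put $\theta_n(c)=p/(q-np)$. The operation $(p,q)\mapsto(p+\mu,q+n\mu)$ preserves this interval and the parity of $q$, and it raises $\theta_n$ by $1$. Start from $Q_0$ and multiply by the factors of $P^a$ in decreasing order of $M$. Just before the factors $P_{n+1}$ are used, the slope is less than $1/(n+2)$, so $0\leq\theta_n<1/2$. Hence Proposition \ref{prop:split} applies at each step, and $P^a\simeq Q_{c(a)}\oplus(\text{negligible})$ for a slope $c(a)$ with odd denominator.

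This slope determines $a$. Indeed $a_1=\lfloor\theta_2(c(a))\rfloor$, which also determines the slope before the factors $P_3$ were used. We then recover $a_2$ from $\theta_4$, and so on. Now apply Lemma \ref{lem:negl}.
\end{proof}

\section{Proof of Proposition \ref{prop:gadget}}

The idea is that a negligible summand need not stay negligible after twisting. We take the summand $S$ of Proposition \ref{prop:split}, twist it, and multiply by $P_2$. This produces rational summands of a new slope.

Put $p=2(M'-M)-1$ and $X=Q_{p/(3p+1)}=\rho^3Q_p$. Let $\beta$ be a twisting with $O(M')$ crossings that acts on slopes by $c\mapsto1/(2M'+1-c)$. Define
\[
T=\rho^2\tau_1^{-1}(X\otimes P_3),\qquad \Gamma_{M,M'}=\beta(T\otimes P_2).
\]

\subsection{The complex of \texorpdfstring{$T$}{T}}

Proposition \ref{prop:split} with $n=2$ gives
\[
P_2\otimes X\simeq P_2^{\oplus(p+1)}\oplus S,\qquad P_3\otimes X\simeq Q_{(2p+1)/(5p+3)}\oplus S.
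\]
Since $Q_1\otimes P_2^*=P_2$, (F1) gives
\begin{equation}\label{eq:adj}
\Hom(Q_1,P_2\otimes Y)\cong\Hom(P_2,Y)\qquad\text{for every complex }Y.
\end{equation}
For $Y=X$ this space has dimension $p+1$. As $\Hom(Q_1,P_2)$ has dimension one, we conclude that $\Hom(Q_1,S)=0$. Hence $\tau_1^{-1}S\simeq S$. By (F4), the dimension of $\Hom(E,-)$ is multiplicative under $\otimes$, so
\[
\dim\Hom(E,S)=2(3p+1)-2(p+1)=4p.
\]
The twisting $\tau_1^{-1}$ sends $(2p+1,5p+3)$ to $(-p-1,2p+1)$, which $\rho^2$ sends to $(-p-1,-1)$. Also $\rho^2$ sends the slopes $1,\infty$ to $1/3,1/2$. Writing $Y=\rho^2S$, we obtain
\begin{equation}\label{eq:T}
T\simeq Q_{p+1}\oplus Y,\qquad \Hom(Q_{1/3},Y)=0,\qquad \dim\Hom(P_2,Y)=4p.
\end{equation}

\begin{lemma}\label{lem:Y}
After a grading shift, $Y$ is a summand of a standard complex $\hat Y$ with $\Hom^1(P_2,\hat Y)=0$.
\end{lemma}

\begin{proof}
Filter a standard complex by the subcomplexes spanned by $V_{\geq j}$ and $\varphi(V_{\geq j})$, where $j$ is the homological degree. The subquotients are sums of copies of $I$ and $\sigma$. So $P_2\otimes X$ is an iterated cone, along maps of degree $1$, of copies of $I$, $\sigma$ and $\sigma\otimes\sigma$, shifted only in ways that preserve $\delta$.

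Normalize $\rho^2$ so that it fixes $I$. It takes these three complexes to shifts of the standard complexes $Q_0$, $Q_{1/3}$ and $Q_{2/5}$. There are nonzero maps $\sigma\otimes\sigma\to\sigma\to I$ of degree $0$, namely $\pi\otimes1$ and $\pi$. By Lemma \ref{lem:standard}(3) the shifts therefore preserve $\delta$. By Lemma \ref{lem:standard}(1), $\rho^2(P_2\otimes X)$ is equivalent to a standard complex $\hat Y$. It has $Y$ as a summand. All three slopes are less than $1/2$, so $\Hom^1(P_2,\hat Y)=0$ by Lemma \ref{lem:standard}(3).
\end{proof}

\subsection{The complex of \texorpdfstring{$\Gamma_{M,M'}$}{Gamma}}

By Lemma \ref{lem:Y}, the space $\Hom(P_2,Y)$ lies in degree $0$. Apply Lemma \ref{lem:lift} to $\hat Y$ and project to the summand $Y$. This gives a linear map $f\mapsto h_f$ from $\Hom(P_2,Y)$ to $\Hom^0(P_2,P_2\otimes Y)$ with $(\pi\otimes1)h_f=f$. It also shows that $f\mapsto(\iota\otimes1)f$ is injective.

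In $P_2\otimes Y$ the end $\NE$ of $P_2$ is glued to the end $\SE$ of $Y$, so
\[
x_{\SW,\NW}=x_{\SW,\NE}\otimes1+1\otimes x_{\SE,\NW}.
\]
A strand of $Q_{1/3}$ joins $\SE$ to $\NW$. So the last term is null-homotopic, by \eqref{eq:T} and Lemma \ref{lem:negl}(3). On $P_2$, both $x_{\SW,\NW}$ and $x_{\SW,\NE}$ represent $\omega=\iota\pi$. Hence, up to homotopy,
\[
h_f\,\omega=x_{\SW,\NW}\,h_f=(\iota\pi\otimes1)h_f=(\iota\otimes1)f.
\]
Thus $f\mapsto h_f\omega$ is injective. Let $f_1,\dots,f_{4p}$ be a basis of $\Hom(P_2,Y)$. By (F2) there are maps $r_a\in\Hom^0(P_2\otimes Y,P_2)$ for which the numbers $\Tr(r_ah_{f_b}\omega)$ form the identity matrix. By (F3) these numbers are the scalars $r_ah_{f_b}$. Therefore
\[
P_2\otimes Y\simeq P_2^{\oplus4p}\oplus Z
\]
for some complex $Z$. Comparing dimensions in \eqref{eq:adj} gives $\Hom(Q_1,Z)=0$.

Since $Q_{p+1}\otimes P_2\simeq Q_{p+3/2}$, we arrive at
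\[
\Gamma_{M,M'}\simeq\beta Q_{p+3/2}\oplus(\beta Q_{1/2})^{\oplus4p}\oplus\beta Z.
\]
The twisting $\beta$ sends the slopes $p+3/2$, $1/2$ and $1$ to $2/(4M+1)$, $2/(4M'+1)$ and $1/(2M')$. The last slope has even denominator, so $\beta Z$ is negligible by Lemma \ref{lem:negl}(3). As $4p=8(M'-M)-4$, this is the asserted decomposition.

\subsection{The diagram}

The tangle $P_3$ joins its ends as $\sigma$ does. So $X\otimes P_3$ has no closed components, and it joins its ends as the slope $(4p+1,3p+1)\equiv(2p+1,5p+3)\pmod 2$ does. Hence $T$ joins its ends as $Q_{p+1}$ does, and both of its strands run from bottom to top. It follows that $T\otimes P_2$ has no closed components and joins its ends as $P_2$ does. So $\Gamma_{M,M'}$ joins them as $R_{M'}$ does, that is, as $I$.

For the width, draw tangles with $\SW$ at the bottom and $\NW,\NE,\SE$ at the top. A twisting is then a $3$-braid placed on top. A rational tangle is one cup followed by a $3$-braid, so it has width $3$. Bending the end $\SE$ down along the right side returns a tangle to the usual position and adds one to its width. In particular every rational tangle has a diagram of width at most $4$ in the usual position. Stacking such a diagram on the ends $\NW,\NE$, with the strand to $\SE$ passing beside it, gives width at most $5$. So the whole construction of $\Gamma_{M,M'}$ takes place in width at most $5$, and bending $\SE$ down at the end gives width at most $6$. The number of crossings is $O(M')$.\qed

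\section{Permanents from knots of bounded width}

We first show that $\nu$ can be read off from the Khovanov homology of two knots. From now on homological degrees are \emph{unshifted}, so that the cube of a diagram with $c$ crossings occupies the degrees $0,\dots,c$.

\begin{lemma}\label{lem:extract}
Let $Z$ be a tangle diagram with $c$ crossings and no closed components which joins its ends as $I$ does. Let $m\geq c+3$ be odd. The closures of $Z\otimes P_m$ and $Z\otimes P_m^*$ are knots, and $\nu(I,Z)$ can be computed in polynomial time from the dimensions of their reduced Khovanov homology over $\F$ in each homological degree.
\end{lemma}

\begin{proof}
The closures are knots because $P_m$ and $P_m^*$ exchange the two strands. Put $C=\Mor(I,Z)$, and give
\[
C^+=C[u],\qquad C^\infty=C[u,u^{-1}],\qquad C^-=C^\infty/C^+
\]
the differential $d+ux$. Let $a_i=\dim H^i(C^+)$ and $b_i=\dim H^i(C^-)$. Let $r$ be the rank of the $\F[u]$-module $H(C^+)$, and let $\nu_i$ be the dimension of its torsion in homological degree $i$. Every $H^i(C^\infty)$ has dimension $r$, and the kernel of $H(C^+)\to H(C^\infty)$ is the torsion. So the long exact sequence gives
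\[
a_i+b_i-r=\nu_i+\nu_{i+1}.
\]
The complex $C^+$ vanishes in negative degrees and $C^-$ vanishes in degrees $\geq c$. Hence $\nu_i=0$ outside $0\leq i\leq c$, and $r=a_{c+1}$. Therefore
\[
2\nu(I,Z)=\sum_{i=-1}^{c}(a_i+b_i-a_{c+1}).
\]

Identifying $z$ with $u$, the complex $\Mor(I,Z\otimes P_m)$ agrees with $C^+$ in degrees less than $m$. Its homology gives $a_i$ for $i\leq c+1$. The complex $P_m^*$ is $[E\to I\to\dots\to I]$. After a shift by $-m-1$, the complex $\Mor(I,Z\otimes P_m^*)$ agrees with $C^-$ in degrees at least $c-m$. Its homology gives $b_i$ for $i\geq-1$. By (F1), these are the reduced Khovanov complexes of the two knots.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arb}]
Let $(a_{ij})$ be an $n\times n$ matrix of nonnegative integers with row sums $d_i\geq1$. Put $\lambda_{ij}=8(n+j-i)-4$ and
\[
A=\bigotimes_{i,j}\Gamma_{i,n+j}^{\otimes a_{ij}},\qquad
B=\bigotimes_{i=1}^nR_i^{\otimes(d_i-1)}\otimes\bigotimes_{j=1}^nR_{n+j},\qquad Z=A\otimes B^*.
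\]
By (F1), $\nu(I,Z)=\nu(B,A)$.

Regard the factors of $A$ as the edges of a bipartite multigraph with $a_{ij}$ edges from row $i$ to column $j$. Expand $A$ using Proposition \ref{prop:gadget}. Up to negligible summands, each edge $ij$ contributes either $R_i$ or one of $\lambda_{ij}$ copies of $R_{n+j}$. By Corollary \ref{cor:indep}, $\nu(B,A)$ counts the terms of this expansion that equal $B$. A term equals $B$ exactly when the edges making the second choice meet every row and every column once. Thus
\begin{equation}\label{eq:per}
\nu(I,Z)=\per(a_{ij}\lambda_{ij}).
\end{equation}

The tangle $Z$ satisfies the hypotheses of Lemma \ref{lem:extract}. The two knots in that lemma are arborescent. They are closures of tangle diagrams of width at most $6$, which can be written down in time polynomial in $n$ and $\max a_{ij}$. Over $\F$, unreduced Khovanov homology is twice as large as reduced homology in each homological degree \cite{Shu}. So the Khovanov homology of these two knots determines \eqref{eq:per}.

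Now let $G$ be an $n\times n$ matrix with entries $0,1$ and no zero row. Computing $\per G$ is $\#$P-hard \cite{Val}. For a prime $\ell>16n$, every $\lambda_{ij}$ is invertible modulo $\ell$. Choose $0\leq a_{ij}<\ell$ with $a_{ij}\lambda_{ij}\equiv G_{ij}\pmod\ell$. Then \eqref{eq:per} gives $\per G$ modulo $\ell$. The first $n$ primes above $16n$ are polynomially bounded in $n$, and their product exceeds $n!$. The Chinese remainder theorem therefore recovers $\per G$.
\end{proof}

\section{From knots of bounded width to braids}

Let $e_i$ be the diagram with a cap followed by a cup on the strands $i$ and $i+1$. Words in the $\sigma_i^{\pm1}$ and $e_i$ can be closed up just as braids can.

\begin{lemma}\label{lem:word}
The closure of a tangle diagram of width $t_0\leq6$, with two ends at the top and two at the bottom, is isotopic to the closure of a word in the $\sigma_i^{\pm1}$ and $e_i$ on $t_0$ strands. The word can be found in polynomial time.
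\end{lemma}

\begin{proof}
Read the diagram cyclically, starting at a level with $t_0$ points. Match each cap with the first later cup that restores the number of points present before that cap. Since $t_0$ is the maximum, all caps and cups are matched, and the pairs are nested like brackets.

Pull each cup back until it sits just above its cap. Do this with a thin finger which passes over the other strands and runs along the right side of the diagram. Because the pairs are nested, the fingers can be kept disjoint. This isotopy adds a bounded number of crossings for each cup. Each matched pair is now a letter $e_i$, and all other levels have $t_0$ points.
\end{proof}

For a diagram $L$ write $\mathcal P_L(y)=\sum_iy^i\dim\Kh^{i,*}(L;\F)$, with the unshifted homological degree. The complex in the next proof is the one used by Rozansky and Willis for links in $\#^k(S^1\times S^2)$ \cite{Roz,Wil}.

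\begin{lemma}\label{lem:twist}
Let $w$ be a word with $k$ letters $e_i$ whose closure $L$ is a knot. Let $b$ be the braid obtained by replacing the $j$-th such letter $e_i$ by $\sigma_i^{-m_j}$, where all $m_j\geq m$. Then
\[
(1-y)^k\,\mathcal P_{L_b}(y)\equiv\mathcal P_L(y)\pmod{y^{m-1}}.
\]
One can choose $m_j\in\{m,m+1\}$, in polynomial time, so that $L_b$ is a knot.
\end{lemma}

\begin{proof}
The complex of $\sigma^{-m_j}$ is equivalent to
\[
E\xrightarrow{\,\xi\,}E\xrightarrow{\,\xi\,}\cdots\xrightarrow{\,\xi\,}E\xrightarrow{\,\sad'\,}I,
\]
with the copies of $E$ in degrees $0,\dots,m_j-1$ \cite[\S6.2]{Kh}. Here $\xi=x_{a_jb_j}$ for a point $a_j$ on the cap and a point $b_j$ on the cup. So $\CKh(L_b;\F)$ is equivalent to a complex which, in degrees less than $m$, agrees with
\[
\Bigl(\CKh(L;\F)[u_1,\dots,u_k],\ d+\sum_ju_jx_{a_jb_j}\Bigr).
\]
Since $L$ is a knot, Lemma \ref{lem:slide} lets us slide each $b_j$ to $a_j$. This removes all the extra terms of the differential. The homology therefore has Poincar\'e series $\mathcal P_L(y)/(1-y)^k$, which proves the congruence.

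For the last statement, start with all $m_j=m$. If the two strands of an inserted twist lie on different components, raising its $m_j$ by one merges these components. Repeat until no such twist remains. Replacing the twists by the letters $e_i$ then cannot join two different components. As the result is the knot $L$, there is only one component.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:extremal}]
Take one of the knots used in the proof of Theorem \ref{thm:arb}. By Lemma \ref{lem:word} it is the closure $L$ of a word on at most $6$ strands, with $c$ crossings and $k\geq1$ letters $e_i$. Choose an integer $m$ of polynomial size with $m\geq c+2$ and $m\geq(c+1)^{1/\varepsilon}$. Let $b$ be a braid as in Lemma \ref{lem:twist} whose closure is a knot. Positive Markov stabilizations bring the number of strands up to $t$. They change neither the knot nor $n_-(L_b)$.

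The polynomial $\mathcal P_L$ has degree at most $c$. By Lemma \ref{lem:twist} it can be computed from the dimensions of $\Kh^{i,*}(L_b;\F)$ in the usual homological degrees $i\leq-n_-(L_b)+c$. By the universal coefficient theorem, these dimensions can be read off from the integral groups in degrees $i\leq-n_-(L_b)+c+1$. Finally $c+1\leq m^\varepsilon\leq n(L_b)^\varepsilon$. So the problem in Theorem \ref{thm:arb}, for the knots used in its proof, reduces to each of the problems in Theorems \ref{thm:main} and \ref{thm:extremal}.
\end{proof}

\section{Open questions}

The number $6$ enters only through the width of $\Gamma_{M,M'}$. A tangle with two ends at the top and two at the bottom has even width, so the next possibility for the same argument is width $4$. We know of no tangle of width $4$ that could replace $\Gamma_{M,M'}$.

\begin{question}
Can the Khovanov homology of closed $4$-braids, or of closed $5$-braids, be computed in polynomial time?
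\end{question}

Characteristic $2$ is used throughout, most visibly in the vanishing of the coefficient $n$ in \eqref{eq:binom} and of the trace $n\tr\bar\gamma$. The classification of Khovanov multicurves is now available over every field \cite{KWZ3}, and it may provide a substitute.

\begin{question}
Is there a fixed $t$ for which the rational Khovanov homology of closed $t$-braids is $\#$P-hard to compute?
\end{question}

Over a field the output has polynomial size, so a refutation of Conjecture \ref{conj} there has to rest on a complexity assumption or separate complexity classes. Over $\Z$ there could be an unconditional obstruction.

\begin{question}
For fixed $t$, is the logarithm of the exponent of the torsion of $\Kh(L_b;\Z)$ bounded by a polynomial in the length of the $t$-braid $b$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BN1} D. Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005), 1443--1499.

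\bibitem{BN2} D. Bar-Natan, \emph{Fast Khovanov homology computations}, J. Knot Theory Ramifications 16 (2007), 243--255.

\bibitem{BS} J. Batson and C. Seed, \emph{A link-splitting spectral sequence in Khovanov homology}, Duke Math. J. 164 (2015), 801--841.

\bibitem{BC} D. J. Benson and J. F. Carlson, \emph{Nilpotent elements in the Green ring}, J. Algebra 104 (1986), 329--350.

\bibitem{BD} L. Bodnarchuk and Y. Drozd, \emph{Stable vector bundles over cuspidal cubics}, Cent. Eur. J. Math. 1 (2003), 650--660.

\bibitem{HN} M. Hedden and Y. Ni, \emph{Khovanov module and the detection of unlinks}, Geom. Topol. 17 (2013), 3027--3076.

\bibitem{JVW} F. Jaeger, D. L. Vertigan and D. J. A. Welsh, \emph{On the computational complexity of the Jones and Tutte polynomials}, Math. Proc. Cambridge Philos. Soc. 108 (1990), 35--53.

\bibitem{KS} T. Kelom\"aki and D. Sch\"utz, \emph{On computational complexity of Khovanov homology}, arXiv:2601.02119.

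\bibitem{Kh} M. Khovanov, \emph{A categorification of the Jones polynomial}, Duke Math. J. 101 (2000), 359--426.

\bibitem{KhS} M. Khovanov and P. Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002), 203--271.

\bibitem{KWZ} A. Kotelskiy, L. Watson and C. Zibrowius, \emph{Immersed curves in Khovanov homology}, arXiv:1910.14584.

\bibitem{KWZ2} A. Kotelskiy, L. Watson and C. Zibrowius, \emph{Khovanov multicurves are linear}, arXiv:2202.01460.

\bibitem{KWZ3} A. Kotelskiy, L. Watson and C. Zibrowius, \emph{On mutation invariance in Khovanov homology}, arXiv:2602.23442.

\bibitem{LP} Y. Lekili and T. Perutz, \emph{Fukaya categories of the torus and Dehn surgery}, Proc. Natl. Acad. Sci. USA 108 (2011), 8106--8113.

\bibitem{Mak} J. A. Makowsky, \emph{Coloured Tutte polynomials and Kauffman brackets for graphs of bounded tree width}, Discrete Appl. Math. 145 (2005), 276--290.

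\bibitem{Man} A. Manion, \emph{The Khovanov homology of 3-strand pretzels, revisited}, New York J. Math. 24 (2018), 1076--1100.

\bibitem{MO} C. Manolescu and P. Ozsv\'ath, \emph{On the Khovanov and knot Floer homologies of quasi-alternating links}, Proceedings of G\"okova Geometry-Topology Conference 2007, 60--81.

\bibitem{MS} H. R. Morton and H. B. Short, \emph{Calculating the 2-variable polynomial for knots presented as closed braids}, J. Algorithms 11 (1990), 117--131.

\bibitem{ORS} P. Ozsv\'ath, J. Rasmussen and Z. Szab\'o, \emph{Odd Khovanov homology}, Algebr. Geom. Topol. 13 (2013), 1465--1488.

\bibitem{PS} J. H. Przytycki and M. Silvero, \emph{Khovanov homology, wedges of spheres and complexity}, arXiv:2305.18648.

\bibitem{Roz} L. Rozansky, \emph{A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$}, arXiv:1011.1958.

\bibitem{Shu} A. Shumakovitch, \emph{Torsion of Khovanov homology}, Fund. Math. 225 (2014), 343--364.

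\bibitem{Tho} B. Thompson, \emph{Khovanov complexes of rational tangles}, arXiv:1701.07525.

\bibitem{Val} L. G. Valiant, \emph{The complexity of computing the permanent}, Theoret. Comput. Sci. 8 (1979), 189--201.

\bibitem{Wil} M. Willis, \emph{Khovanov homology for links in $\#^r(S^2\times S^1)$}, arXiv:1812.06584.

\end{thebibliography}

\end{document}
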